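# Holomorphic forms on spaces of curves on del Pezzo surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peyre asked whether the class of the space of maps from a curve to a Fano variety, suitably normalized, converges in the dimensional completion of the Grothendieck ring as the degree grows. The answer is known to be yes for del Pezzo surfaces of degree at least 5. We show that it is no for every complex del Pezzo surface of degree at most 3 and every curve, and for every quartic del Pezzo surface and every curve of positive genus. The reason is that these spaces carry holomorphic forms of arbitrarily large degree. In particular, spaces of rational curves on a smooth cubic surface need not be rationally connected, and their maximal rationally connected quotients have unbounded dimension.

**Contents.** 1. Introduction. 2. Reduction to pencils of divisors. 3. Rational curves: five fibers. 4. Curves of positive genus: four fibers.

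## 1. Introduction

This paper concerns the birational geometry of spaces of maps from a curve to a del Pezzo surface, and the limiting behavior of their classes in the Grothendieck ring. There are three results.

**I.** *(Theorem 1.5, rational curves, §3)* On a del Pezzo surface of degree at most 3, the spaces of rational curves in the large multiples of a suitable ample class carry holomorphic forms of unbounded degree.

**II.** *(Theorem 1.6, curves of positive genus, §4)* For maps from a fixed curve of positive genus, this happens already in degree 4.

**III.** *(Theorem 1.7, failure of motivic stabilization, §2)* In both cases the normalized classes of these spaces have no limit. This answers Peyre's question for del Pezzo surfaces in all remaining cases except that of rational curves in degree 4.

We begin with the background, and then give precise statements.

**1.1. Notation and background.** We work over $\mathbb C$. Let $\mathbf L=[\mathbb A^1]$. Let $\widehat{\mathcal M}$ be the completion of $K_0(\mathrm{Var}_{\mathbb C})[\mathbf L^{-1}]$ for the dimensional filtration, in which $[Z]\mathbf L^{-i}$ has dimension $\dim Z-i$.

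Fix a smooth projective curve $C$ of genus $g$. For a smooth Fano variety $X$ and a curve class $\beta$, let $\mathrm{Hom}^\beta(C,X)$ be the space of maps of class $\beta$. Each of its components has dimension at least the *expected dimension*
$$e(\beta)=-K_X\cdot\beta+(1-g)\dim X.$$
For a dense open $U\subset X$, let $\mathrm{Hom}^\beta(C,X)_U$ be the open subset of maps whose image meets $U$. The following is a motivic analogue of the Batyrev–Manin–Peyre conjecture.

**1.2. Question (Peyre [P, Question 5.4], in the form given by Faisant [F1, Question 1]).** *For a suitable $U$, does $[\mathrm{Hom}^\beta(C,X)_U]\,\mathbf L^{-e(\beta)}$ converge in $\widehat{\mathcal M}$ as $\beta$ moves arbitrarily far from the boundary inside the dual of the effective cone?*

**1.3.** *What is known.* The expected limit is a motivic Euler product in the sense of Bilu [Bi]. The answer is yes for toric varieties, by work of Bourqui, Bilu–Das–Howe and Faisant [Bo, BDH, F1, F2], and hence for del Pezzo surfaces of degree at least 6. Bernert, Faisant and Glas [BFG, Thm. 2] recently showed that it is yes in degree 5, for every $C$.

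For general $X$ one must pass to the weight filtration even to define the Euler product, and Faisant points out that Question 1.2 can be too optimistic [F1]. The results on hypersurfaces in [BB, Bu] use that filtration. On a del Pezzo surface this difficulty does not arise: the local factors are $1+O(\mathbf L^{-2})$, so the expected limit exists in $\widehat{\mathcal M}$.

**1.4. Del Pezzo surfaces of low degree.** From now on $X$ is a del Pezzo surface of degree at most 4. Write it as the blow-up of $\mathbb P^1\times\mathbb P^1$ at $n=8-K_X^2$ points $(\alpha_i,\alpha_i')\in\mathbb C^2$, with exceptional curves $E_i$. The $\alpha_i$ are distinct, and $4\le n\le 7$. Let $F$ be the class of a fiber of the first projection. For an integer $m\ge\max(10,6g^3)$, put
$$\beta_m=m(-K_X+6F),\qquad H_m=\mathrm{Hom}^{\beta_m}(C,X).$$
These classes run along a ray in the interior of the ample cone. Each $H_m$ is irreducible of the expected dimension (Proposition 2.4).

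By a *holomorphic form* on an irreducible variety we mean a regular form on one, hence any, smooth projective birational model.

**1.5. Theorem.** *Suppose $K_X^2\le3$ and $C=\mathbb P^1$. Then $H_m$ and $H_m/\mathrm{PGL}_2$ carry a nonzero holomorphic form of degree $4m-2$. Their maximal rationally connected quotient has dimension $4m-2$. In particular, they are not unirational.*

**1.6. Theorem.** *Suppose $K_X^2\le4$ and $g\ge1$. Then $H_m$ carries a nonzero holomorphic form of degree $4m+1-g$.*

**1.7. Theorem.** *Suppose $K_X^2\le 3$, or $K_X^2=4$ and $g\ge1$. Then for every dense open $U\subset X$, the sequence*
$$[\mathrm{Hom}^{\beta_m}(C,X)_U]\,\mathbf L^{-e(\beta_m)}$$
*has no convergent subsequence in $\widehat{\mathcal M}$.*

**1.8.** *Remarks.*

(i) Together with §1.3, this shows that for $C$ of positive genus, Question 1.2 has a positive answer for a del Pezzo surface if and only if its degree is at least 5.

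(ii) The failure is not caused by accumulating subvarieties or extra components. The spaces are irreducible of the expected dimension, and the obstruction is birational.

(iii) Our forms contribute to the normalized classes only in weights tending to $-\infty$. So they do not contradict the version of Question 1.2 for the weight filtration, which we do not address.

**1.9. Connections to the geometry of rational curves.** Testa [Te] studied the irreducibility of spaces of rational curves on del Pezzo surfaces. Das–Tosteson [DT], Das–Lehmann–Tanimoto–Tosteson [DLTT] and Tanimoto [Ta] prove homological stability and counting results by describing a map $f$ through the divisors $f^*E_i$. They work with classes for which these divisors can be chosen freely. We use the same description, in a range where they cannot.

For the birational type of spaces of rational curves on hypersurfaces, see [HS, S]. De Jong and Starr [dJS] obtain holomorphic forms on such spaces from the Hodge structure of the target. That source is unavailable here, since the cohomology of $X$ is algebraic.

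**1.10.** *The method.* Composing a map to $X$ with the first projection gives a pencil of divisors on $C$, in which $n$ members are split into two halves. The forms live on the space of such split pencils. In genus 0 we write one down explicitly using five members, and bound its order along every divisorial valuation by a sum over clusters of colliding points. In positive genus four members suffice. There we average the bounds coming from two coordinate systems, which is a valuative form of the Cauchy–Schwarz inequality.

We leave two questions open.

**1.11. Question A.** *Does Question 1.2 have a positive answer for rational curves on quartic del Pezzo surfaces?*

**1.12. Question B.** *On a cubic surface, is the space of rational curves of class $-mK_X$ of general type for $m\gg0$?*

## 2. Reduction to pencils of divisors

Holomorphic forms pull back injectively under dominant rational maps. For a finite Galois extension of function fields, the invariant holomorphic forms are exactly those coming from the smaller field.

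**2.1.** *Logarithmic orders.* Let $K$ be the function field of a smooth variety of dimension $N$. Let $v$ be the valuation of a prime divisor, with ring $\mathcal O$ and uniformizer $t$. Let $\Omega^{\log}$ be the free $\mathcal O$-module of 1-forms with logarithmic poles. It contains $d\log f$ for every $f\in K^*$. Its dual consists of the *logarithmic derivations*, which satisfy $v(\partial f)\ge v(f)$.

For a rational $N$-form $\omega$, let $v^{\log}(\omega)$ be its order relative to a generator of $\bigwedge^N\Omega^{\log}$. This is one more than its order of vanishing, so $\omega$ is regular along the divisor if and only if $v^{\log}(\omega)>0$. As the residue characteristic is 0, the formation of $\Omega^{\log}$ commutes with finite extensions of $(K,v)$.

**2.2.** *Split pencils.* Put $a=2m$. Let $\mathrm{Rat}$ be the space of maps $\phi=(A:B)\colon C\to\mathbb P^1$ of degree $a$. It is open in a projective bundle over $\mathrm{Pic}^aC$, and has dimension $2a+1-g$. Put $S_i=A-\alpha_iB$. Any two of the $S_i$ span the pencil.

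For $r\le n$, let $Y_r$ parametrize maps $\phi\in\mathrm{Rat}$ together with decompositions
$$\operatorname{div}S_i=D_i+D_i',\qquad D_i,D_i'\in\operatorname{Sym}^mC\qquad(1\le i\le r).$$
It is finite and flat over $\mathrm{Rat}$. Over the open set where these $r$ divisors are reduced, let $\widetilde Y_r$ be the $\mathfrak S_a^r$-torsor of orderings of their points.

**2.3. Lemma.** *$\widetilde Y_r$ and $Y_r$ are irreducible.*

*Proof.* The map $\phi\mapsto\operatorname{div}S_i$ to $\operatorname{Sym}^aC$ is dominant with irreducible fibers. So the monodromy group $\Gamma\subset\mathfrak S_a^r$ surjects onto each factor.

Choose $\phi$ with a single, simple ramification point over $\alpha_i$. After composing with a general automorphism of $\mathbb P^1$ fixing $\alpha_i$, it is unramified over the other $\alpha_j$. Moving the branch point around $\alpha_i$ gives a transposition in the $i$th factor alone. The intersection of $\Gamma$ with that factor is normal in $\mathfrak S_a$, so it is everything. Thus $\widetilde Y_r$ is irreducible, and so is $Y_r$ by flatness. ∎

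**2.4. Proposition.** *$H_m$ is irreducible of dimension $e(\beta_m)$, and is birational to a projective bundle over $Y_n\times\mathrm{Pic}^{8m}C$. The curves it parametrizes cover a dense subset of $X$.*

*Proof.* A point of $H_m$ is a pair of maps $\phi,\psi\colon C\to\mathbb P^1$, of degrees $2m$ and $8m$, such that each scheme $D_i=(\phi,\psi)^{-1}(\alpha_i,\alpha'_i)$ has length $m$.

Given a point of $Y_n$, let $\mathcal E\subset\mathcal O_C^2$ be the sheaf of pairs $(s,s')$ such that $s-\alpha_i's'$ vanishes on $D_i$ for all $i$. It has degree $-nm$ and contains $\mathcal O(-\sum D_i)^2$. If $M$ has degree $8m$, then $\deg M(-\sum D_i)\ge m\ge 2g$. Hence $H^1(\mathcal E\otimes M(-p))=0$ for every $p\in C$. So $\mathcal E\otimes M$ is globally generated with vanishing $H^1$.

The spaces $\mathbb PH^0(\mathcal E\otimes M)$ therefore form a projective bundle over $Y_n\times\mathrm{Pic}^{8m}C$. Its dimension is $(20-n)m+2-2g=e(\beta_m)$, and $H_m$ maps injectively to it. Take a point of $Y_n$ where all $\operatorname{div}S_i$ are reduced. By global generation, a general section defines a map $\psi$ of degree $8m$ that avoids the value $\alpha_i'$ on $D_i'$. So the image of $H_m$ is dense. Every component of $H_m$ has dimension at least $e(\beta_m)$, so there is only one. The last assertion also follows from global generation. ∎

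**2.5. Proof of Theorem 1.7, assuming Theorems 1.5 and 1.6.** The use of holomorphic forms to obstruct stabilization goes back to Litt's work on symmetric powers of surfaces [L].

The Hodge–Deligne polynomial extends to a continuous map $\widehat{\mathcal M}\to\mathbb Z[x^{\pm1}]((y^{-1}))$, because a class of dimension at most $j$ has degree at most $j$ in $y$. Along a convergent sequence, the coefficient of $y^0$ is thus eventually constant.

Let $Z$ be irreducible of dimension $N$, with smooth projective model $\overline Z$. Then $[Z]-[\overline Z]$ has dimension less than $N$. By Serre duality, the coefficient of $y^0$ for $[Z]\mathbf L^{-N}$ is
$$\sum_p(-1)^p\,h^{p,0}(\overline Z)\,x^{-p}.$$
By Proposition 2.4, $\mathrm{Hom}^{\beta_m}(C,X)_U$ is dense in $H_m$ and has dimension $e(\beta_m)$. By Theorems 1.5 and 1.6, the degree in $x^{-1}$ of the corresponding polynomial tends to infinity. ∎

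## 3. Rational curves: five fibers

In this section $C=\mathbb P^1$ and $n\ge5$, and we prove Theorem 1.5. The group $\mathrm{PGL}_2$ acts freely on $\widetilde Y_5$. The quotient $\widetilde M$, obtained by fixing the positions of three of the ordered points, is smooth of dimension $N=2a-2$. Let $K$ be its function field. A coordinate $z$ on the universal curve gives polynomials $A,B\in K[z]$, which we regard as binary forms of degree $a$.

**3.1. The form.** For a derivation $\partial$ of $K(z)$, put
$$W(\partial)=B\,\partial A-A\,\partial B=\frac{S_j\,\partial S_i-S_i\,\partial S_j}{\alpha_i-\alpha_j}.$$
We extend derivations of $K$ by $\partial z=0$. Define an $N$-form $\Delta$ by
$$\Delta(\partial_1,\dots,\partial_N)=\det\big(W(\partial_1),\dots,W(\partial_N),W(\partial_z),W(z\partial_z),W(z^2\partial_z)\big),$$
where the determinant is taken in the basis $1,z,\dots,z^{2a}$. It is nonzero, because $W$ identifies the tangent space of $\mathrm{Rat}$ with $H^0(\mathcal O(2a))$.

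Rescaling $(A,B)$ by $c\in K^*$ multiplies $\Delta$ by $c^{4a+2}$. A substitution in $\mathrm{SL}_2(K)$ leaves $\Delta$ unchanged. Indeed, it acts with determinant 1 on $H^0(\mathcal O(2a))$ and on $\mathfrak{sl}_2$, and its derivative only adds combinations of the last three vectors to the others.

Use the ordering of the roots to factor
$$S_i=T_iT_i'\quad(i\le4),\qquad S_5=PQ,$$
with $\deg T_i=\deg T_i'=m$ and $\deg P=4$. Let $p_1,\dots,p_4$ be the roots of $P$, and put
$$G=\sum_{\substack{J\subset\{1,2,3,4\}\\|J|=2}}\ \prod_{j\in J}T_1(p_j)\prod_{j\notin J}T_1'(p_j).$$
Here evaluation at $p_j$ means the resultant with the corresponding linear factor of $P$. Binary quartics have invariants of degrees 2 and 3, so we may choose a nonzero invariant $I$ of degree $m-8$. Define
$$\omega=\frac{G\cdot I(P)}{\operatorname{Res}(A,B)\,\operatorname{Res}(P,Q)\prod_{i=1}^4\operatorname{Res}(T_i,T_i')}\ \Delta .$$

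Every factor is $\mathrm{SL}_2$-invariant. Moreover, $\omega$ does not depend on the scalings:

- If $A,B$, the $T_i'$ and $Q$ are rescaled together, numerator and denominator both have weight $8m+4$.
- Nothing changes under $(T_i,T_i')\mapsto(cT_i,c^{-1}T_i')$.
- Under $(P,Q)\mapsto(cP,c^{-1}Q)$, numerator and denominator both have weight $2m-8$.

So $\omega$ is a well-defined regular top form on $\widetilde M$. It is invariant under $(\mathfrak S_m\times\mathfrak S_m)^4\times(\mathfrak S_4\times\mathfrak S_{a-4})$.

We check that $\omega\ne0$. The quartic $P$ is general, so $I(P)\neq0$. Let $q_1,\dots,q_a\ne0$ be the values of $T_1/T_1'$ at the roots of $S_5$. Suppose $G=0$. By Lemma 2.3, the second elementary symmetric function of any four of the $q_j$ then vanishes. They cannot all be equal, so say $q_1\ne q_2$. Subtracting two such relations shows that any three of $q_3,\dots,q_a$ sum to zero. Then these all vanish, a contradiction.

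**3.2. Proposition.** *The form $\omega$ is holomorphic.*

**3.3.** *Proof of Theorem 1.5, assuming Proposition 3.2.* The translates of $\omega$ under the fifth factor $\mathfrak S_a$ span a nonzero quotient of the permutation representation on 4-element subsets. By Young's rule, this span contains the irreducible representation $(a-j,j)$ for some $j\le4$. That representation has a nonzero $\mathfrak S_m\times\mathfrak S_m$-invariant vector.

This vector descends to a holomorphic top form on $Y_5/\mathrm{PGL}_2$. It pulls back to one on $Y_n/\mathrm{PGL}_2$, which is therefore not uniruled. By Proposition 2.4, both $H_m$ and $H_m/\mathrm{PGL}_2$ dominate $Y_n/\mathrm{PGL}_2$ with rationally connected general fiber. So this variety, of dimension $4m-2$, is their maximal rationally connected quotient, and the form pulls back to them. ∎

The rest of the section proves Proposition 3.2. Fix a prime divisor on a smooth projective model of $\widetilde M$, with $v,\mathcal O,t$ as in §2.1. We must show that $v^{\log}(\omega)>0$.

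**3.4. Clusters.** Choose $z$ so that $p_1,p_2,p_3$ are distinct constants. After a general constant Möbius transformation, all $5a$ roots of the $S_i$ lie in $\mathcal O$. Scale $(A,B)$ to be a primitive pair in $\mathcal O[z]$, and take $P$ and the $T_i$ monic.

A *cluster* is a disc $x=\{u:v(u-c)\ge r\}$, of integer depth $r\ge1$, containing at least two of the roots. Its parent $x^-$ is the disc of depth $r-1$ containing it. Let $o=\mathcal O$ be the disc of depth 0. For distinct roots $u,u'$, the number of clusters containing both is $v(u-u')$.

Blow up $\mathbb P^1_{\mathcal O}$ at points where root sections meet, until these sections are disjoint. We obtain a regular surface $\mathcal C$ whose special fiber $\mathcal C_0$ is a reduced tree of rational curves. Its components correspond to $o$ and the clusters, with $x$ meeting $x^-$. The valuation of the component $x$ is
$$v_x\Big(\sum_j b_j(z-c)^j\Big)=\min_j\,\big(v(b_j)+jr\big).$$
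Let $\mathsf E_x$ be the total transform of the exceptional curve $x$. The $\mathsf E_x$ are mutually orthogonal, and $\mathsf E_x^2=K_{\mathcal C}\cdot\mathsf E_x=-1$.

Put $\mu_x=\min(v_x(A),v_x(B))$ and $\mathcal L=\mathcal O(a)(-\sum\mu_xx)$. As a section of $\mathcal L$, $S_i$ has divisor $Z_i+V_i$, where $Z_i$ is the sum of its root sections and $V_i\ge0$ is vertical. No two of the $V_i$ share a component, since any two of the $S_i$ span the pencil. A point of $\mathcal C_0$ therefore lies on at most two of these five divisors. So $\phi$ extends to a morphism on $\mathcal C$, and the five divisors are disjoint fibers of it.

Let $h_i=v_o(S_i)$ and $h=\sum h_i$. At most one $h_i$ is nonzero. To each cluster $x$ we attach the following numbers.

- $w=\mu_x-\mu_{x^-}$.
- $\epsilon_i$ is the multiplicity of $x$ in $V_i$ minus that of $x^-$. Thus $x$ contains exactly $w+\epsilon_i$ roots of $S_i$.
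- $\epsilon=\epsilon_1+\dots+\epsilon_5$ and $\epsilon'=\epsilon_1+\dots+\epsilon_4$.
- For $i\le4$, $k_i$ and $k_i'$ count the roots of $T_i$ and $T_i'$ in $x$. Put $y_i=(k_i-k_i')/2$ and $|y|^2=\sum y_i^2$.
- $k$ counts the roots of $P$ in $x$.

Since the $V_i$ are disjoint, at most one $\epsilon_i$ is nonzero. Hence $0\le w\le a$, and if $w=0$ then $\epsilon\ge2$. By the choice of $z$, we have $k\le2$.

Unindexed sums will run over all clusters. We have $\mathcal L=\mathcal O(a)(-\sum w\mathsf E_x)$ and $V_i=h_i\mathcal C_0+\sum\epsilon_i\mathsf E_x$. As $\phi$ contracts $V_i$, we have $\mathcal L\cdot V_i=0$, that is,
$$ah_i+\sum w\epsilon_i=0.\tag{3.5}$$

The main estimate is the following. We prove it in §3.11.

**3.6. Lemma.** *We have*
$$v^{\log}(\Delta)\ \ge\ (2a+1)h+\sum\left[\binom{2w+\epsilon+1}{2}-1\right].$$

By (3.5), the right side equals $h+\sum\big[2w^2+w-1+\binom{\epsilon+1}2\big]$. Counting pairs of roots in clusters, and using (3.5) again, we find
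$$
\begin{aligned}
v(\operatorname{Res}(A,B))&=a(h_1+h_2)+\sum(w+\epsilon_1)(w+\epsilon_2)=\sum w^2,\\
v(\operatorname{Res}(T_i,T_i'))&=mh_i+\sum k_ik_i'=\sum\Big[\frac{w^2+\epsilon_i^2}{4}-y_i^2\Big],\\
v(\operatorname{Res}(P,Q))&=4h_5+\sum k(w+\epsilon_5-k),\\
v(G\cdot I(P))&\ge\sum k\min(k_1,k_1').
\end{aligned}
$$
Therefore
$$v^{\log}(\omega)\ \ge\ h-4h_5+\sum c_x,\tag{3.7}$$
where
$$c_x=w-1+|y|^2+\binom{\epsilon+1}{2}-\frac{\epsilon'^2}{4}-k(w+\epsilon_5-k)+k\min(k_1,k_1').\tag{3.8}$$

**3.9. Lemma.** *Let $x$ be a cluster.*

*(a) We have $c_x\ge0$. The inequality is strict unless $\epsilon'<0$.*

*(b) If $\epsilon_5<0$, then $c_x>3w|\epsilon_5|/a$.*

*Proof.* Note that $\min(k_1,k_1')=(w+\epsilon_1)/2-|y_1|$, and that $2y_i\equiv w+\epsilon_i\pmod 2$.

**Case 1: $\epsilon'=0$.** Here $\epsilon=\epsilon_5$, and (3.8) becomes
$$c_x=\begin{cases}
w-1+|y|^2+\binom{\epsilon+1}{2}&(k=0),\\[2pt]
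w/2+|y|^2-|y_1|+\binom{\epsilon}{2}&(k=1),\\[2pt]
3+|y|^2-2|y_1|+\epsilon(\epsilon-3)/2&(k=2).
\end{cases}$$
If $k=2$, then $c_x\ge2+\epsilon(\epsilon-3)/2\ge1$. If moreover $\epsilon=-j<0$, then $c_x\ge2+j(j+3)/2>3j\ge3wj/a$.

Let $k\le1$. If $w=0$, then $y=0$ and $\epsilon\ge2$, so $c_x\ge1$. Suppose $w\ge1$. The $y_i$ are all integers or all half-integers, so $|y|^2\ge|y_1|$. Also $|y|^2\ge1$ if $w=1$. Thus
$$c_x\ge \frac w2+\binom{\epsilon+1-k}{2}>0.$$
If $\epsilon=-j<0$, then
$$c_x-\frac{3wj}a\ \ge\ \frac w2+\binom j2-\frac{3wj}a .$$
The right side is affine in $w$. It is nonnegative at $w=0$, and at $w=a$ it is $a/2+j(j-7)/2\ge m-6>0$. So it is positive for $0<w\le a$.

**Case 2: $\epsilon=\epsilon'\ne0$.** Put $b=|y|^2+\epsilon(\epsilon+2)/4$. If $\epsilon$ is odd, then some $y_i$ is a half-integer. So $b\ge0$ always, and $b>0$ if $\epsilon>0$.

If $k=0$, then $c_x=w-1+b$. This is at least $b$ when $w\ge1$. When $w=0$, we have $\epsilon\ge2$, so $b\ge2$ and $c_x\ge1$.

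If $k=1$, then $c_x=b+\min(k_1,k_1')\ge b$.

If $k=2$, then $c_x=3+b+\epsilon_1-2|y_1|$. This is at least $7/4$ when $\epsilon_1\ge0$. When $\epsilon_1=\epsilon<0$, it equals
$$(|y_1|-1)^2+y_2^2+y_3^2+y_4^2+\frac{(\epsilon+3)^2-1}{4},$$
which is nonnegative by the same parity observation. ∎

**3.10.** *Proof of Proposition 3.2, assuming Lemma 3.6.* We apply (3.7) and Lemma 3.9.

If $h_i>0$ for some $i\le4$, then $h_5=0$, so $v^{\log}(\omega)\ge h>0$.

If $h_5>0$, then (3.5) gives $3h_5\le\sum_{\epsilon_5<0}3w|\epsilon_5|/a<\sum c_x$. So again $v^{\log}(\omega)>0$.

If $h=0$ and there is a cluster, take one of depth 1. Its $\epsilon_i$ are nonnegative, so its $c_x$ is positive.

If $h=0$ and there is no cluster, then $\phi$ and its roots define an $\mathcal O$-point of $\widetilde M$. As $\omega$ is regular on $\widetilde M$, it is regular along the divisor. ∎

**3.11. Proof of Lemma 3.6.** We use the logarithmic normal sheaf of $\phi$, familiar from the deformation theory of logarithmic stable maps. Let
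$$\mathcal T=\omega_{\mathcal C/\mathcal O}^{-1}=\mathcal O(2)\Big(-\sum\mathsf E_x\Big),\qquad \mathcal F=\mathcal L^2\Big(-\sum_iV_i\Big)=\mathcal O(2a)(-\Sigma),$$
where $\Sigma=h\mathcal C_0+\sum(2w+\epsilon)\mathsf E_x\ge0$.

*Step 1: logarithmic derivations give sections of a normal sheaf.* Suppose a derivation $\partial$ of $K(z)$ does not decrease $v_x$. Then $v_x(W(\partial))\ge v_x(S_i)+v_x(S_j)$ for all $i\ne j$. So $W(\partial)$ is a section of $\mathcal F$ at the generic point of $x$. This applies to $t^r\partial_z$, which generates $\mathcal T$ along a component of depth $r$. We obtain an exact sequence
$$0\to\mathcal T\xrightarrow{\ W\ }\mathcal F\to\mathcal N\to0.$$

Let $\partial$ be a logarithmic derivation of $K$. For $c\in\mathcal O$, the derivation $\partial+(\partial c)\partial_z$ kills $z-c$. So it does not decrease $v_x$ for any disc $x$ containing $c$.

Near a point of $\mathcal C_0$, choose $c$ in the deepest disc whose component passes through that point. Then $W(\partial)+(\partial c)W(\partial_z)$ is a local section of $\mathcal F$. Two such local sections differ by a section of $\mathcal T$, since $v(\partial(c-c'))\ge v(c-c')$. So $W(\partial)$ defines a global section of $\mathcal N$.

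*Step 2: $H^1(\mathcal N)=0$.* Let $\Gamma$ be the union of the components of $\mathcal C_0$ on which $\mathcal T\to\mathcal F$ vanishes identically. On a component not contracted by $\phi$, this map is generically $d\phi\ne0$. So $\phi$ contracts every component $x$ of $\Gamma$, and
$$\mathcal F\cdot x=-\sum_iV_i\cdot x=\sum_iZ_i\cdot x\ge0.$$
As $\Gamma$ is a forest of rational curves, $H^1(\mathcal F|_\Gamma)=0$. The surjection $\mathcal N/t\mathcal N\to\mathcal F|_\Gamma$ has kernel of finite support, so $H^1(\mathcal N/t\mathcal N)=0$. Since $H^1$ is right exact here, Nakayama's lemma gives $H^1(\mathcal N)=0$.

*Step 3: lengths.* Let $\ell(\mathcal F)$ and $\ell(\mathcal T)$ be the colengths of $H^0(\mathcal F)$ in $H^0(\mathcal O(2a))$ and of $H^0(\mathcal T)$ in $H^0(\mathcal O(2))$. Write $h^1$ for the length of $H^1$.

View the determinant defining $\Delta$ as an alternating $N$-linear function on $H^0(\mathcal N)$. On elements coming from $H^0(\mathcal F)$, its valuation is at least $\ell(\mathcal F)-\ell(\mathcal T)$. To see this, replace the last three vectors by the image of a basis of $H^0(\mathcal T)$.

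By Step 2, the image of $H^0(\mathcal F)$ in $H^0(\mathcal N)$ has colength $h^1(\mathcal T)-h^1(\mathcal F)$. With Step 1, this gives
$$v^{\log}(\Delta)\ge\big(\ell(\mathcal F)+h^1(\mathcal F)\big)-\big(\ell(\mathcal T)+h^1(\mathcal T)\big).$$
Since $H^1(\mathcal C,\mathcal O(2a))=0$, Riemann–Roch gives
$$\ell(\mathcal F)+h^1(\mathcal F)=\chi\big(\mathcal O(2a)|_\Sigma\big)=2ah-\tfrac12\,\Sigma\cdot(\Sigma+K_{\mathcal C})=(2a+1)h+\sum\binom{2w+\epsilon+1}{2}.$$
In the same way, $\ell(\mathcal T)+h^1(\mathcal T)$ is the number of clusters. ∎

This completes the proof of Theorem 1.5.

## 4. Curves of positive genus: four fibers

In this section $g\ge1$. By Proposition 2.4, Theorem 1.6 will follow once we find a nonzero holomorphic top form on $Y_4$.

Let $J=\mathrm{Pic}^aC$. Let $\mathbb P\to J$ be the projective bundle of nonzero pairs $(A,B)$ up to scaling; it compactifies $\mathrm{Rat}$. Choose a smooth projective model $Y$ of $Y_4$ on which the maps $\tau\colon Y\to\mathbb P$ and $Y\to(\operatorname{Sym}^mC)^8$ are morphisms. On $C\times Y$ we have a universal line bundle $L$ with sections $A,B$, and
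$$\operatorname{div}S_i=D_i+D_i'+C\times V_i.$$
Here the $V_i$ are disjoint effective divisors on $Y$. Put $V=\sum V_i$. Let $R_i$ be the pullback to $Y$ of the divisor $\{D_i\cap D_i'\ne\varnothing\}$ in $(\operatorname{Sym}^mC)^2$, and put
$$\Xi=R_1+R_2+R_3+R_4+(m-g+1)V.$$
The following two propositions together show that $K_Y$ is effective.

**4.1. Proposition.** *The class $\tau^*K_{\mathbb P}+\Xi$ is effective.*

**4.2. Proposition.** *The Jacobian divisor $K_Y-\tau^*K_{\mathbb P}$ is at least $\Xi$.*

**4.3.** *Proof of Proposition 4.1.* We write line bundles additively. For a line bundle $M$ on $C\times Y$, let $\lambda(M)\in\operatorname{Pic}Y$ be its determinant of cohomology. We use Deligne's pairing [De]. It is symmetric and bilinear, it satisfies
$$\langle M,M'\rangle=\lambda(M+M')-\lambda(M)-\lambda(M')+\lambda(0),$$
and $\langle D,M\rangle$ is the norm of $M|_D$ when $D$ is a relative effective divisor. In particular,
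$$\langle D_i,L-D_i\rangle=R_i+mV_i.$$
The Euler sequence gives $\tau^*K_{\mathbb P}=-2\lambda(L)$.

Choose an effective theta characteristic $\kappa=b_1+\dots+b_{g-1}$ on $C$, and put $q(M)=\lambda(M+\kappa)$. Then $q(M+M')=q(M)+q(M')+\langle M,M'\rangle$. Serre duality gives $q(-M)=q(M)$, so $2q(M)=\langle M,M\rangle$. Hence
$$q(D_1-D_2)+q(D_1+D_2-L)=q(L)-\langle D_1,L-D_1\rangle-\langle D_2,L-D_2\rangle,$$
and similarly for $D_3,D_4$. Also $\lambda(L)=q(L)-\langle L,\kappa\rangle$. Combining these,
$$
\begin{aligned}
\tau^*K_{\mathbb P}+\Xi={}&-q(D_1-D_2)-q(D_1+D_2-L)-q(D_3-D_4)-q(D_3+D_4-L)\\
&+\sum_{j=1}^{g-1}\big(2L|_{b_j\times Y}-V\big).
\end{aligned}
$$

Each term on the right is effective. If $M$ has degree 0 on the fibers, then $-q(M)$ has a theta section, which is nonzero wherever $H^0(C,M+\kappa)=0$. At a general point of $Y$, the triples $(D_1,D_2,L)$ and $(D_3,D_4,L)$ are each general, because $|L-D_i|$ is base point free for $m\ge2g$. So the four theta sections are nonzero.

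The Wronskian $B\,dA-A\,dB$, evaluated at $b_j$, is a nonzero section of $2L|_{b_j\times Y}$. It is proportional to $S_l\,dS_i-S_i\,dS_l$ for all $l\neq i$, so it vanishes along every $V_i$. ∎

**4.4.** *Setup for Proposition 4.2.* Fix a prime divisor on $Y$. Extend its valuation to the function field $K$ of $\widetilde Y_4$, and use the notation $v,\mathcal O,t$ of §2.1 there. The roots of the $S_i$ are now $\mathcal O$-points of $C$. Choose $z\in\mathbb C(C)$ that is regular and étale at their reductions, and separates the distinct reductions. Let $\eta_J$ be the pullback of a nonzero invariant $g$-form on $J$.

**4.5. Lemma.** *Fix $i$. Let $u_1,\dots,u_a$ be the roots of $S_i$, in any order, and put $z_j=z(u_j)$. Then*
$$\prod_{j<l}(z_j-z_l)\,dz_1\wedge\dots\wedge dz_a=\gamma\,\zeta_1\wedge\dots\wedge\zeta_{a-g}\wedge\eta_J,$$
*where $v(\gamma)\ge2v(R_i)$, each $\zeta$ has the form $dz_j$ or $d\log(z_j-z_l)$, and $\zeta_1=dz_1$.*

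*Proof.* In this proof, a cluster of depth $d\ge1$ is an equivalence class of roots for the relation $v(z_j-z_l)\ge d$. Write $N=k+k'$ for its size, where $k$ roots lie in $D_i$ and $k'$ in $D_i'$. Then $v(R_i)=\sum kk'$, and the Vandermonde product has valuation $\sum\binom N2$.

Let $r\ge0$ be minimal such that there are at least $2g$ clusters of depth $r+1$. Choose $2g-1$ roots from distinct clusters of that depth, avoiding the cluster of $u_1$. Let $D$ be their sum.

The restriction $H^0(\omega_C)\otimes\mathcal O\to\omega_C|_D\cong\mathcal O_D$ is injective modulo $t$, since $\deg D>2g-2$. The colength of $\mathcal O_D$ in $\mathcal O^{2g-1}$ is at most $\binom{2g-1}2r\le2g^2r$. Let $f_1dz,\dots,f_gdz$ be a basis of $H^0(\omega_C)$. It follows that some $g$ of the chosen roots, say $u_1^*,\dots,u_g^*$, satisfy
$$e:=v\big(\det f_\mu(u^*_\nu)\big)\le2g^2r.$$

Put $s=2g^2r+1$, and let $x_\nu$ be the cluster of depth $s$ containing $u_\nu^*$. Divide the roots into $g+1$ groups: $x_1,\dots,x_g$, and the rest. Order each group, putting $u_\nu^*$ first in $x_\nu$ and $u_1$ first in the last group. Replace $z_j$ by $z_j-z_l$, where $u_l$ is a nearest earlier root in the same group, whenever this difference has positive valuation. This change of variables is unitriangular.

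Consider the differences of valuation at least $d$. Their number is $a$ minus the number of nonempty intersections of a group with a cluster of depth $d$. For $d\ge s$, these intersections are just the clusters. For $d<s$, there are at most $g$ more of them. So the valuations of the differences add up to at least $\sum(N-1)-g(s-1)$.

The invariant 1-forms on $J$ pull back to $\sum_jf_\mu(u_j)\,dz_j$. In the new variables, the coefficient of $dz(u_\nu^*)$ is
$$\sum_{u\in x_\nu}f_\mu(u)\equiv|x_\nu|\,f_\mu(u_\nu^*)\pmod{t^s}.$$
The determinant of these coefficients has valuation $e$, because $e<s$. So we can replace the wedge of the $g$ forms $dz(u^*_\nu)$ by $\eta_J$, at the cost of dividing by this determinant. The remaining $a-g$ variables give the $\zeta$'s, and $dz_1$ is among them.

Finally, $\binom N2+N-1-2kk'\ge\lceil N/2\rceil-1\ge0$. At each depth $d\le r$ there are fewer than $2g$ clusters, so these terms sum to at least $m-2g+1$ at that depth. Therefore
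$$v(\gamma)-2v(R_i)\ \ge\ r(m-2g+1)-g(s-1)-e\ \ge\ r(m-2g+1-4g^3)\ \ge\ 0.$$
∎

**4.6.** *Proof of Proposition 4.2.* Let $\Omega$ be the pullback of a local generator of $K_{\mathbb P}$ at the center of $v$, and put $\delta=v^{\log}(\Omega)>0$. By §2.1 it suffices to prove $\delta>v(\Xi)$, since both sides scale by the ramification index. Suppose instead that $\delta\le v(\Xi)$.

Put $h_i=v(V_i)$ and $\rho=a+1-g$. Choose $p\in C(\mathbb C)$ distinct from the reductions of all the roots, and trivialize the Poincaré bundle along $p$. For a primitive pair $(A,B)$, the value $s_i=S_i(p)$ then has valuation $h_i$.

Any two of the sections, $S_i$ and $S_j$, serve as homogeneous coordinates on the fibers of $\mathbb P\to J$. Each lies in a space of dimension $\rho$, and is determined by its divisor and its value at $p$. The left side of Lemma 4.5 is, up to a unit, the pullback of a local generator of the canonical bundle of $\operatorname{Sym}^aC$. Hence, up to a unit,
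$$\Omega=(s_is_j)^\rho\,\gamma_i\gamma_j\cdot d\log(s_i/s_j)\wedge\zeta^{(i)}\wedge\zeta^{(j)}\wedge\eta_J.\tag{4.7}$$
Here $\gamma_i$ and $\zeta^{(i)}=\zeta_1\wedge\dots\wedge\zeta_{a-g}$ are given by Lemma 4.5 for $S_i$. All the 1-forms in (4.7) lie in $\Omega^{\log}$, so
$$\delta\ge\rho(h_i+h_j)+2v(R_i)+2v(R_j).\tag{4.8}$$

Add (4.8) for two complementary pairs. Since $\rho\ge2(m-g+1)$, we get $2\delta\ge2v(\Xi)$. So equality holds in (4.8) for every pair. In particular, for every pair and all choices in Lemma 4.5, *the 1-forms in (4.7) are a basis of $\Omega^{\log}$.* We draw two conclusions.

First, roots $u$ of $S_i$ and $u'$ of $S_j$, with $i\ne j$, have different reductions. Otherwise $dz(u)\equiv dz(u')\pmod{t\,\Omega^{\log}}$, although Lemma 4.5 lets us include both in the basis. It follows that every $h_i$ is zero. For if $h_i>0$, the other three sections would be proportional modulo $t$.

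Second, let $f=S_1/S_2$, and let $\partial$ be the derivation of $K$ induced by rescaling $f$, so that $\partial f=f$. It fixes the roots of $S_1$ and $S_2$, and $\partial\log(s_1/s_2)=1$. So it is integral on the basis for the pair $(1,2)$, and is therefore logarithmic.

At a root $u$ of $S_3$, the value $f(u)$ is a nonzero constant. Differentiating gives
$$f(u)+\frac{df}{dz}(u)\cdot\partial\big(z(u)\big)=0,$$
so $\frac{df}{dz}(u)$ does not have positive valuation. By the first conclusion, $f$ is regular on $C_{\mathcal O}$ near $u$. So no other root of $S_3$ has the same reduction as $u$, and $v(R_3)=0$.

By symmetry, every $v(R_i)$ is zero. Then $v(\Xi)=0<\delta$, a contradiction. ∎

This completes the proof of Theorem 1.6, and with it that of Theorem 1.7.
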